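\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bM}{\mathbb M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\en}{\mathfrak e}

\title{Global kinetic theory in the Boltzmann--Grad limit,\\ up to a vanishing fraction of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic hard spheres at low density, discarding a sphere and its partner whenever it collides twice within one short period. The discarded fraction tends to zero with the period. For every datum of finite energy and entropy, and on every time interval, the empirical density approaches the DiPerna--Lions solutions of the Boltzmann equation. We also obtain a large deviation upper bound for all times and all paths, with the functional of Rezakhanlou and Bouchet. The dynamics contains no noise, and no regularity of the solution is assumed.
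\end{abstract}

\section{Introduction}

Lanford \cite{La} derived the Boltzmann equation from $N$ hard spheres of diameter $\eps$, with $N\eps^{d-1}=1$, for a fraction of the mean free time. On a comparable interval, Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS1,BGSS2} described the fluctuations and the large deviations of the empirical density. The time restriction was later lifted by Deng, Hani and Ma \cite{DHM1,DHM2} for the law of large numbers, and in \cite{OA1} for the central limit theorem. See also \cite{DJW} for potentials and \cite{Qi} for singular data.

The long-time theorems assume that the Boltzmann equation has a regular solution with Gaussian decay. For general large data, the only global solutions known are the renormalized solutions of DiPerna and Lions \cite{DL}. Global weak solutions have been obtained from particles with random collisions \cite{Rez2}. Here we reach them from a deterministic gas.

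Cut time into periods of length $s$. The spheres move and scatter by Newton's laws, with one exception: if a sphere collides for the second time in a period, it is discarded together with its partner. The initial states are independent with density $f^0$, and this is the only randomness. Let
\[
\pi^\eps_t:=\frac1N\sum_{i\text{ present at }t}\delta_{z_i(t)} .
\]
For any $T>0$, when $\eps\to0$ and then $s\to0$, the following holds (Theorems \ref{LLN} and \ref{LD}).

\begin{enumerate}
\item \emph{Vanishing loss.} The fraction of spheres discarded before $T$ tends to zero.
\item \emph{Law of large numbers.} If $f^0$ has finite energy and entropy, $\pi^\eps$ approaches the set of renormalized solutions of the Boltzmann equation with datum $f^0$, uniformly on $[0,T]$.
\item \emph{Large deviations.} If $f^0$ is continuous and bounded by a Maxwellian, then for every closed set of paths
\[
\bP_\eps(\pi^\eps\in\mathbf F)\lesssim\exp\Big(-N\inf_{\mathbf F}\cF\Big),
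\]
where $\cF$ is the renormalized form of the functional of \cite{Rez1,Bou}. No smallness is required of the time, the datum or the deviation.
\end{enumerate}

Thus, once $o(N)$ particles are given up, molecular chaos holds for all times, even beyond a possible singularity of the solution. The first item is not a perturbative fact, since the collision rate of a renormalized solution may be infinite. It comes from the $H$ theorem: each discarded sphere consumes a large amount of relative entropy.

We fall short of the same statement for the gas in which nothing is discarded, and our theorems do not contain those of \cite{DHM1,DHM2}. In that gas we cannot exclude that the descendants of a few dense clusters fill a macroscopic part of the system. We also have no rate at which $s$ may decrease with $\eps$, and we prove no large deviation lower bound. Finally, convergence is to a set of solutions; renormalized solutions need not be unique \cite{OA2}.

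Section \ref{strategy} explains the method. Section \ref{graphs} defines the model and removes degenerate collisions. Section \ref{pseudo} compares the gas with a random one, whose deviations are estimated in Section \ref{cost}. The last two sections treat the limit $s\to0$.

\section{Strategy}\label{strategy}

We use no series expansion. At fixed $s$, we bound directly the equilibrium probability of a macroscopic history. Three observations make this possible.

The first is that the gas produces its own noise. Prescribe who collides with whom, and the initial and final positions. The trajectory then solves a boundary value problem which is nearly convex, hence stable. If all scattering angles are perturbed by $\delta=\eps^{2/3}$, the solution moves by much less than a diameter, and phase space volumes change by a factor $e^{o(N)}$. So deterministic probabilities are bounded by those of a gas with slightly random angles. This convexity is that of semi-dispersing billiards \cite{BFK}. Shadowing of collision chains by small scatterers appears in \cite{Bol}, and the comparison is in the spirit of stochastic stability \cite{Ki}. The point here is uniformity in $N$.

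The second observation is that a particle leaving a collision with a random angle sees a Poisson environment, even on an event of probability $e^{-CN}$. Indeed, everything older that it can meet is present at one common time, where only an estimate on entropy is needed.

This information is obtained when a free flight begins, before we know which of its encounters will take place. The third step is therefore to let each flight announce how it will end, and to sum over the announcements with suitable weights. The bookkeeping recalls the entropy proof of Br\'egman's bound on permanents \cite{Ra}. It gives exactly the Poisson cost of the collision flux.

The rule which discards particles serves to bound the number of descendants of a flight. All degenerate events can then be deleted along with their consequences. The passage to the limit $s\to0$ follows the compactness method of \cite{DL,Li}.

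\section{Collision graphs}\label{graphs}

\subsection{Hard-sphere model}

Let $d\in\{2,3\}$, $\D=\mathbb T^d\times\mathbb R^d$ and $N\eps^{d-1}=1$. Fix $T>0$, and let $s=T/n_s$ with $n_s$ an integer. The initial states $z_i=(x_i,v_i)$ are independent with density $f^0$, and their law is $\bP_\eps$. Spheres which overlap another one at time $0$ are discarded. We fix a centred Maxwellian probability density $M$ on $\D$, and write $\bM_\eps$ for the initial law when $f^0=M$.

The \emph{periods} are the intervals $[ks,(k+1)s)$. A sphere has status $\sigma=1$ (\emph{fresh}) if it has not collided since the start of the current period, and $\sigma=0$ otherwise. Spheres move freely until two of them touch, with normal $\omega=(x_*-x)/\eps$. If both are fresh they \emph{scatter}:
\[
(v',v_*')=\mathcal R_\omega(v,v_*):=\big(v-((v-v_*)\cdot\omega)\omega,\ v_*+((v-v_*)\cdot\omega)\omega\big).
\]
Otherwise both are discarded. Each sphere has at most $n_s+1$ collisions, and simultaneous or tangential collisions occur only for a null set of data. We denote by $R^\eps$ the fraction of spheres discarded up to time $T$.

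A \emph{flight} is a maximal straight piece of a trajectory in $[0,T]$. It is born at time $0$ or at a scattering. It dies at time $T$, or in a collision with another flight, its \emph{partner}. At a scattering the two incoming flights are the \emph{parents} of the two outgoing ones, which are \emph{siblings}. The \emph{line} of a flight is its prolongation to all times.

\subsection{Law of large numbers}

Set $\en(a,b)=a\log(a/b)-a+b$ and $H(f|g)=\int\en(f,g)$. We shall often use
\begin{equation}\label{young}
ax\le\en(a,b)+b(e^x-1),\qquad a\le Kb+\frac{2\,\en(a,b)}{\log K}\quad(K\ge e^2).
\end{equation}
On collision parameters, the measure
\[
d\lambda=\tfrac12((v-v_*)\cdot\omega)_+\,dt\,dx\,dv\,dv_*\,d\omega
\]
is invariant under $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$ and $(v,v_*,\omega)\mapsto(v_*,v,-\omega)$. A function is \emph{symmetric} if it is invariant under the second map, with statuses exchanged. For a symmetric $q\ge0$, define gain and loss terms by
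\[
\int G(q)\phi=\int q\,(\phi'+\phi'_*)\,d\lambda,\qquad\int L(q)\phi=\int q\,(\phi+\phi_*)\,d\lambda .
\]
With $D=\partial_t+v\cdot\nabla_x$, the Boltzmann equation is the case $q=ff_*$ of
\begin{equation}\label{controlled}
Df=G(q)-L(q).
\end{equation}
Let $f$ be a path of probability densities, weakly continuous in $L^1$, with $H(f_t|M)$ bounded. It is a \emph{renormalized solution} of \eqref{controlled} if $G(q)/(1+f)$ and $L(q)/(1+f)$ are locally integrable and
\[
D\log(1+f)=\frac{G(q)-L(q)}{1+f}.
\]
Let $\cS(f^0)$ be the set of renormalized solutions on $[0,T]$ with $q=ff_*$ and $f_0=f^0$ such that
\[
H(f_t|M)+\int_{[0,t]}\en(ff_*,f'f'_*)\,d\lambda\le H(f^0|M)\qquad(t\le T).
\]
We write $\|\cdot\|_{BL}$ for the bounded Lipschitz norm on measures.

\begin{theorem}[Global derivation]\label{LLN}
Let $f^0$ be a probability density with $H(f^0|M)<\infty$. For all $T,\eta>0$,
\[
\lim_{s\to0}\limsup_{\eps\to0}\ \bP_\eps\Big(R^\eps>\eta\ \text{ or }\ \inf_{f\in\cS(f^0)}\sup_{t\le T}\|\pi^\eps_t-f_t\|_{BL}>\eta\Big)=0 .
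\]
\end{theorem}

By a diagonal argument, the conclusion also holds along some sequence $s_\eps\to0$.

The main step concerns a fixed $s$. The \emph{observables} are the following three measures:
\begin{itemize}
\item the empirical measure $\pi^\eps_{\rm in}$ of the $N$ initial states;
\item the measure $\Pi^\eps=dt\,\pi^\eps_t$, with the status recorded;
\item the flux $Q^\eps$, which gives mass $1/2N$ to the parameters $(t,x,v,v_*,\omega,\sigma,\sigma_*)$ of each collision, in each of the two orders.
\end{itemize}
Say that sets of initial data have \emph{bounded energy} if $\sum|v_i|^2\le CN$ on them. The sum of $|v|^2$ over all flights is then $O(N)$, so the observables stay in a weakly compact set. Covering it by finitely many small balls gives the following \emph{selection principle}. From any such sets one can extract, along a subsequence, subsets of relative probability $e^{-o(N)}$ on which the observables converge uniformly.

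If $\Pi$ has densities $F_\sigma$ and $Q$ has densities $q_{\sigma\sigma_*}$ with respect to $\lambda$, set
\[
J(\Pi,Q)=\sum_{\sigma,\sigma_*}\int\en\big(q_{\sigma\sigma_*},F_\sigma(v)F_{\sigma_*}(v_*)\big)\,d\lambda .
\]
Otherwise set $J=+\infty$.

\begin{proposition}\label{fixed}
Fix $s$. Let $E_\eps$ have bounded energy, and suppose that the observables converge uniformly on $E_\eps$ to $(\pi_{\rm in},\Pi,Q)$. If $\bM_\eps(E_\eps)\ge e^{-IN}$ along a sequence, then
\[
H(\pi_{\rm in}|M)+J(\Pi,Q)\le I .
\]
\end{proposition}

Until the end of Section \ref{cost}, $s$ is fixed. Constants $C$ may depend on all parameters except $\eps$, unless stated otherwise.

\subsection{Estimates at a fixed time}

\begin{lemma}\label{slice}
Let $t\le T$ and $A\subset\{1,\dots,N\}$. Under $\bM_\eps$, on the event that $A$ is the set of spheres present at time $t$, their states have density at most $C^NM^{\otimes A}$. Here $C$ depends only on $T$ and $M$.
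\end{lemma}

\begin{proof}
Fix the spheres discarded at time $0$, in at most $2^N$ ways, and integrate them out. Fix also the ordered list of the $k$ pairs discarded later. The trajectory is recovered by running the hard-sphere flow backward and inserting these pairs. By Liouville's theorem and conservation of energy, each insertion contributes a factor $2\eps^{d-1}MM_*\,d\lambda$, and the remaining factor is $M^{\otimes A}$. The insertion times are ordered, so the total is at most $\sum_k(CN^2\eps^{d-1})^k/k!=e^{CN}$.
\end{proof}

For $N$ independent spheres, suppose that the expected number of subsets having some property is at most $\gamma N$. The union bound gives
\begin{equation}\label{rare}
\mathrm{Prob}\,(\text{at least $\alpha N$ disjoint subsets have the property})\le(e\gamma/\alpha)^{\alpha N}\qquad(e\gamma\le\alpha).
\end{equation}
For fixed $\alpha$ and small $\gamma$, this beats any factor $C^N$. By Lemma \ref{slice}, it can therefore be used at any fixed time of the dynamics.

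\subsection{Removing degenerate flights}

A set of flights is \emph{closed} if it contains the partner and the parents of each of its elements. Its elements are called \emph{retained}. To keep a set closed, deleting a flight forces us to delete its partner, their children, and so on. Successive scatterings along such a chain lie in different periods, so at most $2^{n_s+3}$ flights are lost.

The \emph{schedule} of a closed set lists the spheres that are discarded initially or have a deleted flight, with the rank of their first missing flight. If these spheres are withdrawn at the birth of that flight, the resulting dynamics produces exactly the retained flights. The number of schedules with at most $2\alpha N$ entries is at most $e^{\varpi(\alpha)N}$, where $\varpi(\alpha)\to0$ as $\alpha\to0$.

Given $\kappa,\varrho>0$, and $\Delta<\kappa/2$ dividing $s$, call a closed set \emph{regular} if the following hold.
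\begin{enumerate}
\item[(a)] Retained flights have speed at most $1/\kappa$. They and their siblings last at least $\kappa$. Their collisions satisfy $(v-v_*)\cdot\omega\ge\kappa$, and occur at distance at least $\kappa$ from $s\mathbb Z$ and at least $\eps$ from $\Delta\mathbb Z$.
\item[(b)] Two retained flights stay at distance at least $\eps+\eps^{5/4}$ while both exist, except during a time $\kappa/8$ after a common birth or before a common death. Siblings are not partners.
\item[(c)] Let a retained flight $\ell$ collide at time $t$. Apart from its partner, no retained flight existing at some time of $[t-\kappa,t)$ has its line within $2\eps$ of $\ell$ during $[t-\kappa,t]$.
\item[(d)] Partition $\D$ into cubes of side about $1/\log N$. At each multiple of $\kappa$, each cube $U$ contains at most $\varrho N|U|$ retained flights.
\end{enumerate}
Each retained flight exists at some multiple of $\kappa$. Hence every limit of the empirical distribution of their lines has density at most $\varrho(T/\kappa+1)$.

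\begin{lemma}\label{clean}
Given $I,\alpha>0$, there are $\kappa,\varrho$ with the following property. For each $\Delta$ as above and small $\eps$, outside a set of $\bM_\eps$-measure $e^{-(I+1)N}$, at most $\alpha N$ spheres are discarded initially and some regular closed set omits at most $\alpha N$ flights.
\end{lemma}

\begin{proof}
Consider a period starting at $t_0$. A flight meeting it lies either on the free line of a sphere at $t_0$, or on a line issued from a collision of two such lines. Leave aside the condition on siblings in (a), and require durations and distances to $s\mathbb Z$ of at least $2\kappa$. A violation of (a)--(c) involves at most three flights. It is thus witnessed by at most six spheres, through a condition on their states at $t_0$.

Under the product law, parametrize a witness of $k$ spheres by one position, the velocities, and the times and impact parameters of $k-1$ approaches within $2\eps$ which connect them. The Jacobian is $\eps^{(d-1)(k-1)}$ times a product of cross-sections, which is integrable against the Maxwellians. Each violation confines the parameters to a small set, of one of two kinds.
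\begin{itemize}
\item Its measure vanishes with $\kappa$: a large speed, a grazing collision, a time near $s\mathbb Z$, or two times within $3\kappa$ of each other.
\item Its measure vanishes with $\eps$: an impact parameter in a shell of relative width $\eps^{1/4}$, a time near $\Delta\mathbb Z$, or an approach besides the $k-1$ chosen ones. The last case, which includes siblings meeting again before $T$, forces a relative velocity into finitely many cones of vanishing aperture.
\end{itemize}
The expected number of witnesses is therefore at most $(\gamma(\kappa)+o(1))N$, with $\gamma(\kappa)\to0$. By Lemma \ref{slice} and \eqref{rare}, for small $\kappa$ a maximal disjoint family of witnesses has size at most $\alpha'N$, with $\alpha'$ as small as we wish. In each period, delete the flights of its spheres which meet the period, and close the set. Every violation is destroyed. In particular all short flights are deleted, so they are few, and we delete their siblings as well.

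For (d), the union of the overfull cubes meeting $\{|v|\le1/\kappa\}$ has volume at most $1/\varrho$. There are $e^{o(N)}$ possible unions. For large $\varrho$, \eqref{rare} shows that they contain at most $\alpha'N$ flights altogether. Delete these and close the set again. The total loss is at most $C\alpha'N$, with $C$ depending only on $s$ and $T$.

At time $0$, a maximal disjoint family of overlapping pairs has at most $\alpha'N$ elements, by \eqref{rare}. The other discarded spheres are disjoint and each overlaps one of these. Their number is at most $C\alpha'N$.
\end{proof}

\section{Pseudo-trajectories}\label{pseudo}

Fix a schedule and a bounded continuous $\phi_0$ with $\int e^{\phi_0}M=1$. Put $\delta=\eps^{2/3}$, and call the intervals $I_p=[(p-1)\Delta,p\Delta)$ \emph{windows}.

A \emph{pseudo-trajectory} is generated as follows. The spheres not withdrawn at time $0$ are independent with density $e^{\phi_0}M$. They obey the rules of Section \ref{graphs} and the schedule, with two changes.
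\begin{itemize}
\item At a scattering with midpoint $x$ and normal $\omega$, a vector $\omega'$ is drawn uniformly in the cap of radius $\delta$ around $\omega$. The spheres restart from $x\mp\eps\omega'/2$ with velocities $\mathcal R_{\omega'}(v,v_*)$.
\item A flight born at a scattering is invisible to the others until the end of its window.
\end{itemize}
The construction stops if two visible spheres overlap. Its law is denoted by $\widetilde\bM_\eps$.

A pseudo-trajectory is a \emph{shadow} of a true trajectory if it has the same collisions as the retained flights, if times, positions and velocities differ by at most $C\eps^{4/3}$, and if the incoming normals at scatterings differ by at most $\delta$.

\begin{proposition}\label{shadow}
Let all elements of $E$ have a regular closed set with the given schedule, and let $\widetilde E$ be the set of their shadows. Then
\[
\bM_\eps(E)\le\exp\Big(-\inf_E\sum_{i\ \rm retained}\phi_0(z_i)+o(N)\Big)\,\widetilde\bM_\eps(\widetilde E).
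\]
\end{proposition}

\begin{proof}
Integrate out the spheres withdrawn at time $0$. Different collision graphs give disjoint sets, so we fix the graph, including the lifts of the flights to $\mathbb R^d$.

\smallskip\noindent\emph{Step 1. Coordinates.}
Prolong to time $T+1$ each flight which does not end in a scattering, including the withdrawn children of retained flights. Let $\beta$ be the collection of initial positions and of positions at $T+1$. To each scattering $c$ attach $y_c=(t_c,x_c,\omega'_c)$ and the incoming normal $\omega_c$. Incoming flights end at $x_c\mp\eps\omega_c/2$, and outgoing ones start at $x_c\mp\eps\omega_c'/2$. These data determine the duration $t_e$ and the velocity $v_e$ of each flight $e$, hence the defects
\[
\zeta_c=(v',v'_*)-\mathcal R_{\omega'_c}(v,v_*)\in\mathbb R^{2d}.
\]
Pseudo-trajectories satisfy $\zeta=0$, and true ones satisfy in addition $\omega=\omega'$. Near a regular trajectory, $\zeta_c$ is a smooth function with bounded derivatives of the variables of $c$ and of at most four neighbours. It depends on $\omega$ only through $\eps\omega$.

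Treat the velocities of all flights as free variables. Replacing them by the initial velocities and the defects is a triangular change of variables with unit Jacobian. Replacing them by the $(t_c,x_c,\omega_c)$ and the final positions is also triangular in time, with Jacobian
\[
\mathsf J=\prod_c\eps^{d-1}|(v-v_*)\cdot\omega_c|\ \prod_et_e^{-d}.
\]
Restricting to $\zeta=0$, we obtain for true trajectories and for pseudo-trajectories respectively
\begin{equation}\label{volumes}
dz=\frac{\mathsf J\,d\beta}{|\det\partial_y(\zeta|_{\omega=\omega'})|},\qquad dz\prod_cd\omega'_c=\frac{\mathsf J\,d\beta\prod_cd\omega_c}{|\det\partial_y\zeta|},
\end{equation}
where $z$ denotes the initial data.

\smallskip\noindent\emph{Step 2. Stability.}
We claim that at a regular trajectory $\mathsf A=\partial_y\zeta$ satisfies $\|\mathsf A^{-1}\|\le C$ on $\ell^2$. Let $\dot y$ be a variation and $\dot\zeta=\mathsf A\dot y$. Let $a_e^-$ and $a_e^+$ be the values of $\dot x_c-v_e\dot t_c$ at the birth and the death of $e$, with value $0$ at times $0$ and $T+1$. Then $t_e\dot v_e=a_e^+-a_e^-$, up to an error of norm $O(\eps\|\dot y\|)$. Since $\mathcal R$ conserves momentum and energy,
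\[
\sum_{\rm out}\dot v_e-\sum_{\rm in}\dot v_e=O(|\dot\zeta_c|),\qquad\sum_{\rm out}v_e\cdot\dot v_e-\sum_{\rm in}v_e\cdot\dot v_e=O(|\dot\zeta_c|).
\]
Multiply by $\dot x_c$ and $-\dot t_c$ and sum over $c$. The left side becomes $\sum_e\dot v_e\cdot(a_e^--a_e^+)$, so
\[
\sum_et_e|\dot v_e|^2\le C\|\dot\zeta\|\,\|\dot y\|+C\eps\|\dot y\|^2 .
\]
The incoming velocities at $c$ differ by at least $\kappa$, so their two vectors $a_e^+$ control $(\dot t_c,\dot x_c)$. Each $a_e^+$ is controlled by $\dot v_e$ and by the variation at the birth of $e$. The graph has bounded degree and depth at most $n_s$, whence $\|(\dot t,\dot x)\|\le C\|\dot v\|+C\eps\|\dot y\|$.

Finally, $\partial_\omega\mathcal R_\omega$ is bounded below by $|(v-v_*)\cdot\omega|\ge\kappa$. This gives $\|\dot\omega'\|\le C\|\dot\zeta\|+C\|\dot v\|$. Together these inequalities yield $\|\dot y\|\le C\|\dot\zeta\|$ for small $\eps$.

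\smallskip\noindent\emph{Step 3. Construction of shadows.}
Let $y^0$ be a regular trajectory, with normals $\omega^0$. Keep $\beta$ fixed and put $\omega_c=\exp_{\omega^0_c}\xi_c$, with independent tangent vectors $\xi_c$ uniform in the ball of radius $\delta-\eps$. Then $\zeta(y^0,\omega)=\eps\mathsf B\xi+O(\eps\delta^2)$ componentwise, with $\mathsf B$ bounded on $\ell^2$. Since $d\le3$, we have $\eps\sqrt N\le1$, so this vector has norm $O(\delta)$.

The second derivative of $\zeta$ is bounded from $\ell^2\times\ell^2$ to $\ell^2$. The contraction principle gives a solution of $\zeta(y,\omega)=0$ with
\[
\|y-y^0+\eps\mathsf A^{-1}\mathsf B\xi\|_{\ell^2}\le C\delta^2=C\eps^{4/3}.
\]
By Hoeffding's inequality, with probability at least $1/2$ all components of $\eps\mathsf A^{-1}\mathsf B\xi$ are at most $\eps\delta\log N$. For these $\xi$ we have $\|y-y^0\|_\infty\le C\eps^{4/3}$, and in particular $|\omega'_c-\omega_c|\le\delta$.

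By (b), this displacement creates no new contact between visible flights. By (a), the collisions that discard a pair persist, and no collision changes window or period. We have constructed a shadow.

\smallskip\noindent\emph{Step 4. Comparison of volumes.}
The matrices in \eqref{volumes}, at the trajectory and at its shadow, are $\mathsf A+O(\eps)$ in operator norm. Their size is $O(N)$, so the determinants agree up to $e^{O(N\eps)}$. The factors $\mathsf J$ and the Maxwellian weights agree up to $e^{o(N)}$. The admissible $\omega$ fill a proportion $e^{-o(N)}$ of the volume of the product of the caps.

Two trajectories with the same $\beta$ and a common constructed shadow are at distance $O(\delta)$ in $\ell^2$. They coincide, by Step 2. Integrating \eqref{volumes} in $\beta$ proves the proposition.
\end{proof}

\section{The cost of collisions}\label{cost}

We prove Proposition \ref{fixed}. Fix $\alpha$, take $\kappa,\varrho$ from Lemma \ref{clean}, and fix $\Delta$ and an integer $m\ge2$. Restricting $E_\eps$, we may assume that all its elements have a regular closed set with the same schedule, and that
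\[
\bM_\eps(E_\eps)\ge e^{-(I+\varpi(\alpha))N-o(N)}.
\]
Flights are now retained flights unless otherwise stated.

\subsection{Generations and fates}

A \emph{source} is an initial sphere, or a scattering with a retained child. Colour the pairs (sphere, rank of a flight) with colours in $\{1,\dots,m\}$. A source takes the colour of its outgoing flight on the sphere of smaller index. The \emph{generation} of a source and of its children is $j=(k,\text{colour})$, where $k$ is the birth window, and $k=0$ at time $0$. Generations are ordered lexicographically, and $j+1$ is the one after $j$. ``Older'' refers to this order.

The \emph{true fate} of a flight is one of the following:
\begin{itemize}
\item \emph{exempt}, if its partner has the same generation;
\item \emph{wait}$(p)$, if it dies in $I_p$ with a younger partner;
\item \emph{hit}$(p)$, if it dies in $I_p$ with an older partner;
\item \emph{survive}, to which we assign the window $p=T/\Delta+1$.
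\end{itemize}
A hit is completed by the data $(t,\omega,v_*,\sigma_*)$ of the collision.

By the selection principle, we may assume that the empirical measures of sources and of flights, marked with all the data above and those of their partners, converge uniformly on $E_\eps$. We may also assume that, in the limit, the colours of distinct sources are uniform and independent of each other and of the uncoloured data. Indeed a random colouring has this property for each trajectory, by the law of large numbers. By Fubini's theorem, one colouring works for half of $E_\eps$.

The sources in window $k$ of a pseudo-trajectory are determined by the flights born in earlier windows. We can therefore draw the random variables one generation at a time, and let each new flight \emph{announce} a fate. For a flight $\ell$ of generation $j$, born in window $k$, and for $r>k$:
\begin{itemize}
\item the \emph{obstacles} in $I_r$ are the older non-exempt flights which announced a window after $r$;
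\item the \emph{targets} in $I_r$ are the older flights which announced wait$(r)$ and have not been hit by a generation before $j$.
\end{itemize}
A fate with window $p>k$ is \emph{admissible} if the line of $\ell$ touches no obstacle in $I_r$ for $k<r<p$. For hit$(p)$ we require also that it touch the line of a target in $I_p$. The first such target is declared hit, and supplies the data of the collision. The fate exempt is always admissible. By (c), the true fates of a shadow are admissible.

Let $\phi_j(\ell,\text{fate})$ be bounded and continuous. For a source $y$ of generation $j$, put
\[
Z(y)=\mathbb E\prod_{\ell\text{ child of }y}\ \sum_{\text{admissible fates}}e^{\phi_j(\ell,\text{fate})}.
\]
The expectation is over the variable drawn at $y$, given the earlier generations. For an initial source it is restricted to speeds at most $2/\kappa$. The sources of one generation use independent variables. By successive conditioning,
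\[
\widetilde{\mathbb E}\sum_{\text{admissible announcements}}\ \prod_yZ(y)^{-1}\prod_\ell e^{\phi_j(\ell,\text{fate})}\le1 .
\]
Keep only the true fates, and use $\log Z\le Z-1$. We get
\begin{equation}\label{cheb}
\widetilde\bM_\eps(\widetilde E_\eps)\le\exp\Big(-\inf_{\widetilde E_\eps}\Big[\sum_\ell\phi_j(\ell,\text{true fate})-\sum_y(Z(y)-1)\Big]\Big).
\end{equation}

\subsection{Poisson statistics}

For a density $g$ of lines with status, and a symmetric function $\chi$, write
\[
[\ell,g]^\chi_r=\sum_{\sigma_*}\int_{I_r}dt\int\chi\,((v-v_*)\cdot\omega)_+\,g(t,x_\ell(t),v_*,\sigma_*)\,dv_*\,d\omega,\qquad\langle h,g\rangle^\chi_r=\int[\ell,g]_r^\chi\,h(d\ell).
\]
The last expression is symmetric in $h$ and $g$. We omit $\chi$ when $\chi=1$.

Consider the non-exempt flights of generation $j$ born before window $r$. Let $f^+_{j,r}$ be the limiting density of those with death window at least $r$, and $f^-_{j,r}$ that of those with death window after $r$. Let $\tau_{j,r}$ be the limiting density of the targets in $I_r$ for generation $j$. All these densities are bounded, by (d). Put
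\[
n_r(\ell)=\sum_{i<j}[\ell,f^-_{i,r}]_r,\qquad u_p(\ell)=\exp\Big(-\sum_{k<r<p}n_r(\ell)\Big).
\]
Define a measure $\cK_j(\ell,\cdot)$ on fates as follows. It gives mass $1$ to exempt. It gives mass $u_p$ to wait$(p)$, and to survive for the corresponding $p$. On hit$(p)$ it is
\[
u_p(\ell)\,\tau_{j,p}(t,x_\ell(t),v_*,\sigma_*)\,((v-v_*)\cdot\omega)_+\,dt\,d\omega\,dv_* .
\]
For a scattering $y$, let $Z^\infty(y)$ be the product of $\cK_je^{\phi_j}(\ell)$ over its retained children. For an initial source, let $Z^\infty=\int_{|v|\le2/\kappa}(\cK_je^{\phi_j})\,e^{\phi_0}M$.

\begin{lemma}\label{poisson}
Remove from $E_\eps$ a suitable subset of vanishing relative measure. Then, uniformly over shadows with their true fates, $\limsup N^{-1}\sum_yZ(y)$ is at most the integral of $Z^\infty$ against the limiting measure of the sources.
\end{lemma}

\begin{proof}
Fix a generation $j$ with window $k$, and put $t_0=k\Delta$. Work under $\bM_\eps(\cdot\,|E_\eps)$. At time $t_0$, mark each sphere which carries an older non-exempt flight. The mark $\gamma$ records its birth and death windows and whether it is a target. All obstacles and targets of generation $j$ are marked.

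There are at most $C^N$ markings. Neglect those of probability less than $C^{-2N}$, and condition on one of the others. By Lemma \ref{slice}, the marked states then have density at most $C'^N$ with respect to the product of Maxwellians. Reveal them one by one, and let $g_i$ be their conditional densities. The chain rule for entropy gives $\mathbb E\sum_iH(g_i|M)\le CN$. Since speeds are bounded,
\begin{equation}\label{UI}
\mathbb E\,\frac1N\sum_i\int g_i\mathbf 1_{\{g_i>K\}}\le\frac C{\log K}\qquad\text{for large }K.
\end{equation}
By the law of large numbers for martingales, $\bar g_\gamma=N^{-1}\sum_{\gamma_i=\gamma}g_i$ converges weakly, in probability, to the limiting density $g_\gamma$ of the spheres with mark $\gamma$.

\smallskip\noindent\emph{Step 1. Independent test lines.}
For a line $\ell=(x,v)$, let $X(\ell)$ be the point process of its approaches to marked lines during $[-1,T+1]$. A point is $(t,b,v_*,\gamma)$, where $t$ is the time of closest approach and $\eps b$ is the offset, with $|b|\le2$. Take the origin of time at $t_0$. For continuous $\chi$, the sum of the conditional means of $\int\chi\,dX(\ell)$ over spheres with mark $\gamma$ is $\mathcal A_\eps\bar g_\gamma(\ell)$, where
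\[
\mathcal A_\eps g(x,v)=\int dt\,dv_*\,|v-v_*|\int_{b\perp v-v_*}\chi(t,b,v_*)\,g\big(x+t(v-v_*)+\eps b,v_*\big)\,db .
\]
For bounded velocities, $\mathcal A_\eps$ is uniformly bounded on $L^1$. On the spatial Fourier mode $\xi$, its kernel in $(v,v_*)$ is bounded by
\[
C\sup_b\Big|\int\chi(t,b,v_*)\,e^{2\pi it\xi\cdot(v-v_*)}\,dt\Big| .
\]
This tends to $0$ in $L^2(dv\,dv_*)$ as $|\xi|\to\infty$, uniformly in $\eps$. So high frequencies of the bounded part of $\bar g_\gamma$ are negligible, and \eqref{UI} controls the unbounded part. On low frequencies, weak convergence suffices. Hence $\mathcal A_\eps\bar g_\gamma\to\mathcal A_0g_\gamma$ in $L^1$, in probability.

Now take at most four random lines, independent of the gas, each with bounded speed and bounded density. Assume that they converge in probability, and that at almost every time their mutual distances divided by $\eps$ tend to infinity in probability.

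A marked line with density at most $K$ approaches one of them with probability $O(K/N)$. It has two approaches with probability $o(1/N)$, since the second confines $v_*$ to a set of vanishing measure. The unbounded parts are again controlled by \eqref{UI}. Thus the conditional intensities add up to a limit which depends only on the test lines, the largest of them tends to zero, and multiple contributions are negligible.

These are the hypotheses of the martingale theorem on Poisson convergence \cite{Br}. Given the test lines, the processes $X(\ell)$ converge to independent Poisson processes with intensities
\[
g_\gamma(t,x_\ell(t),v_*)\,|v-v_*|\,dt\,db\,dv_* .
\]

\smallskip\noindent\emph{Step 2. Most sources are good.}
Let $k\ge1$. Choose $y=(t,x,v,v_*,\omega)$ independently of the gas, according to $\lambda$ restricted to $t\in I_k$ and to the speed and non-grazing bounds of (a). Fix which of its children are retained. Let $Z^+(y)$ be the supremum of $Z$ over all displacements of $y$ and of the marked lines allowed in a shadow. We claim that $Z^+\le Z^\infty+o(1)$ in probability.

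Displacements of size $C\eps^{4/3}$ change the points of $X$ by $o(1)$. The integrand defining $Z$ is a bounded function of the processes $X$ of the children, almost surely continuous under the Poisson limit. So we may take the supremum over these displacements inside the expectation without changing the limit. The limiting expectation is at most $Z^\infty(y)$, because the windows are disjoint and the law of a first hit is bounded by the intensity.

Fix the centre of the cap, as a given shift of $\omega$ in a measurable frame. Step 1, applied to the two children, gives the limit of the mean of the cap average. Apply it also to the four children produced by two independent draws of $\omega'$. Two draws give velocities which differ by order $\delta\gg\eps$, so the separation hypothesis holds. The variance of the cap average therefore tends to zero.

Moving the centre by $\iota\delta$ changes the average by $O(\iota)$. Finitely many shifts are thus enough, and the claim follows. For $k=0$, the same argument with one and then two independent initial states gives $Z\le Z^\infty+o(1)$ directly.

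\smallskip\noindent\emph{Step 3. The actual sources are good.}
Let $\iota>0$, and approximate $Z^\infty$ in $\lambda$-measure by a bounded continuous $\bar Z$. With high probability, the set $\mathcal B=\{Z^+>\bar Z+\iota\}$ has $\lambda$-measure as small as we wish. It depends only on the marks and the marked states.

By (a), each actual source of generation $j$ gives a pair of unmarked spheres, present at $t_0$, whose lines touched during $I_k$. These pairs are disjoint. Under the product law, given the marked states, the expected number of such pairs with parameters in $\mathcal B$ is at most $CN\lambda(\mathcal B)$. Use \eqref{rare}, Lemma \ref{slice} and a union bound over markings. With high probability, only an arbitrarily small fraction of the sources lies in $\mathcal B$.

The same estimate for deterministic open sets shows that the limiting measure of the sources is absolutely continuous with respect to $\lambda$. As $Z$ is bounded, we can let $\bar Z\to Z^\infty$ and $\iota\to0$.
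\end{proof}

Let $\Lambda_j$ be the limiting measure of the flights of generation $j$ with their true fates. Let $\pi^\alpha_{\rm in}$, $F^\alpha$ and $Q^\alpha$ be the limiting observables of the retained flights. Proposition \ref{shadow}, \eqref{cheb} and Lemma \ref{poisson} bound $I+\varpi(\alpha)$ from below by
\[
\langle\pi^\alpha_{\rm in},\phi_0\rangle+\sum_j\int\phi_j\,d\Lambda_j-\int(Z^\infty-1),
\]
the last integral being over the sources. This bound extends to bounded Borel $\phi_j$, by bounded approximation almost everywhere for $\Lambda_j+d\ell\otimes\cK_j$. In particular,
\begin{equation}\label{dual}
\cK_je^{\phi_j}\equiv1\ \text{ for all }j\quad\Longrightarrow\quad I+\varpi(\alpha)\ge\langle\pi^\alpha_{\rm in},\phi_0\rangle+\sum_j\int\phi_j\,d\Lambda_j .
\end{equation}

\subsection{Choice of the weights}

Let $\psi$ be a bounded continuous symmetric function of the collision parameters. Define
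\[
a_{j,r}(\ell)=[\ell,f^+_{j,r}]^{e^\psi}_r,\qquad S_{j,r}(\ell)=\frac\Delta m+\sum_{i\ge j}a_{i,r}(\ell).
\]
Thus $S_{j,r}$ is the biased rate at which a line is hit in $I_r$ by the generations still to come. For $\ell$ of generation $j$, born in window $k$, put
\[
h_r(\ell)=\Big[\ell,\frac{\tau_{j,r}}{S_{j,r}}\Big]^{e^\psi}_r,\qquad x_r=h_r+S_{j+1,r},\qquad W_p=\frac{1-1/m}{u_p}\prod_{k<r\le p}\frac1{1+x_r},
\]
with $x_r=0$ for $r>T/\Delta$. Choose
\[
e^{\phi_j}=\begin{cases}1/m&\text{for exempt},\\ W_p\,S_{j+1,p}(\ell)&\text{for wait}(p),\\ W_p\,e^\psi/S_{j,p}(\ell_*)&\text{for hit}(p)\text{ with target }\ell_*,\\ W_p&\text{for survive}.\end{cases}
\]
These $\phi_j$ are bounded. They satisfy $\cK_je^{\phi_j}=1$, by the telescoping identity
\[
\sum_px_p\prod_{r\le p}(1+x_r)^{-1}+\prod_r(1+x_r)^{-1}=1 .
\]

We now evaluate \eqref{dual}. In the rest of this section, $C$ does not depend on $\Delta$ or $m$. Exempt flights have mass at most $C/m$. Together with the factors $1-1/m$, they contribute at least $-C(\log m)/m$.

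The factors $1/u_p$ contribute $\sum_r\sum_{i<j}\langle f^-_{i,r},f^-_{j,r}\rangle_r$. Next use $\log(1+x_r)\le h_r+S_{j+1,r}$. The terms $S_{j+1,r}$ subtract at most
\[
\frac Cm+\sum_r\sum_{i<j}\langle f^+_{i,r},f^+_{j,r}\rangle^{e^\psi}_r .
\]
By symmetry of the bracket, the terms $h_r$ of generation $j$ subtract $\sum_r\int\tau_{j,r}\,a_{j,r}/S_{j,r}$.

Attribute the last quantity to the targets. Consider a collision in $I_p$ between an older flight $\ell_*$ of generation $i$ and a younger one of generation $j$. The flight $\ell_*$ is a target for exactly the generations $j'$ with $i<j'\le j$. With all functions evaluated at $\ell_*$, this collision contributes
\[
\psi+\log\frac{S_{i+1,p}}{S_{j,p}}-\sum_{i<j'\le j}\frac{a_{j',p}}{S_{j',p}}\ \ge\ \psi-\frac{a_{j,p}}{S_{j,p}},
\]
because $a_{j',p}/S_{j',p}\le\log(S_{j',p}/S_{j'+1,p})$.

The densities $f^\pm_{j,r}$ do not depend on the colour of $j$. If that colour is $\mathsf c$, it follows that $a_{j,p}/S_{j,p}\le1/(m-\mathsf c+1)$. The younger flight has each colour with frequency at most $2/m$, so these losses add up to at most $C(\log m)/m$.

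For the same reason, the sums over $i<j$ equal half the sums over all $i,j$, up to $C/m$. Finally, $\sum_jf^\pm_{j,r}$ and $F^\alpha$ are bounded, have bounded speeds, and differ by at most $C(\Delta+1/m)$ in $L^1(dt\,dx\,dv)$. Altogether,
\[
I+\varpi(\alpha)\ge\langle\pi^\alpha_{\rm in},\phi_0\rangle+Q^\alpha(\psi)-\int(e^\psi-1)F^\alpha F^\alpha_*\,d\lambda-C\Big(\Delta+\frac{\log m}m\Big),
\]
where the integral includes the sum over statuses. Choose $\Delta$ and $m$ so that the last term is at most $\alpha$, and let $\alpha\to0$.

The retained observables are dominated by $(\pi_{\rm in},\Pi,Q)$, with a deficit of mass $O(\alpha)$. So $\Pi$ has a density $F$, and $F^\alpha\to F$ in $L^1$. Taking $\psi=-1$, Fatou's lemma gives $\int FF_*\,d\lambda<\infty$. Dominated convergence then yields, for all $\phi_0$ and $\psi$,
\[
I\ge\langle\pi_{\rm in},\phi_0\rangle+Q(\psi)-\int(e^\psi-1)FF_*\,d\lambda .
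\]
The supremum of the right side is $H(\pi_{\rm in}|M)+J(\Pi,Q)$. This proves Proposition \ref{fixed}. \qed

\section{The Boltzmann equation}\label{boltz}

Call a limit as in Proposition \ref{fixed} an \emph{$s$-path}, and $H(\pi_{\rm in}|M)+J$ its \emph{cost}. By Lemma \ref{clean}, we may suppose that only $o(N)$ spheres are discarded initially. Write
\[
f=F_0+F_1,\qquad g=F_1,\qquad q=\sum q_{\sigma\sigma_*},\qquad q_1=q_{11},\qquad q_0=q-q_1 .
\]
Thus $q_1$ counts scatterings and $q_0$ counts discarded pairs. The balance of particles passes to the limit and gives
\begin{equation}\label{balance}
Df=G(q_1)-L(q),\qquad f_0=\pi_{\rm in},\qquad Dg\le-L(q_1)\ \text{ in each period},
\end{equation}
with $g=f$ at the start of each period. All terms are integrable, and the energy is bounded. Since $Q$ has no atom in time, $\pi_t^\eps\to f_t$ uniformly in $t$. Moreover $R^\eps\to2\int q_0\,d\lambda$.

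Put $a=ff_*$, $b=f'f'_*$, $c=gg_*$ and $w=MM_*$. By convexity,
\begin{equation}\label{convex}
J\ge\int\big[\en(q_1,c)+\en(q_0,a-c)\big]d\lambda\ge\int\en(q,a)\,d\lambda .
\end{equation}

\subsection{Entropy and discarded mass}

\begin{lemma}\label{Hthm}
Let $\Psi=\int_{q_1}^q\log(u/w)\,du$. An $s$-path of finite cost satisfies
\begin{equation}\label{Hid}
H(f_t|M)+\int_{[0,t]}\big[\en(q_1,b)+\Psi\big]d\lambda=H(f_0|M)+\int_{[0,t]}\en(q,a)\,d\lambda .
\end{equation}
As $s\to0$, both $\int q_0\,d\lambda$ and $\int\Psi^-d\lambda$ tend to $0$, uniformly over $s$-paths of cost at most $I$.
\end{lemma}

\begin{proof}
We argue period by period. Suppose that $H(f_{t_0}|M)<\infty$ at the start of a period. The function $g$ decreases along characteristics. Multiplying its equation by $\log^+(g/M)$ gives
\begin{equation}\label{freshent}
\int_{\rm period}q_1\log^+(c/w)\,d\lambda\le H(f_{t_0}|M).
\end{equation}
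With \eqref{convex}, this shows that $q_1\log^+(q_1/w)$ is integrable. Furthermore,
\[
q_1\log^+\frac{f'}{M'}\le q_1\log^+\frac{q_1}w+M'_*f',\qquad q\log^-\frac fM\le\en(q,a)+a+Mf_* ,
\]
and the right sides are integrable.

Multiply \eqref{balance} by $\log(f/M)$ truncated at $\pm K$, and let $K\to\infty$. The terms which increase the entropy are dominated by the bounds just obtained, and the others converge monotonically. The increment of $H$ is therefore
\[
\int\big[q_1\log(b/w)-q\log(a/w)\big]d\lambda .
\]
The integrand equals $\en(q,a)-\en(q_1,b)-\Psi+b-a$, and $\int(b-a)\,d\lambda=0$. This proves \eqref{Hid} on the period.

We have $\Psi\ge-w$ and $\Psi\ge q_0(\log(q/w)-1)$. Hence $H(f_t|M)$, $\int\en(q_1,b)\,d\lambda$ and $\int\Psi^+d\lambda$ are bounded by a constant $C$ independent of $s$. In particular, for large $K$,
\begin{equation}\label{high}
\int_{\{q>Kw\}}q_0\,d\lambda\le\frac C{\log K}.
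\end{equation}
Use \eqref{freshent} where $c>Kw$, and \eqref{young} elsewhere. This gives
\[
\int_{\rm period}q_1\,d\lambda\le CK^2s+\frac C{\log K}.
\]
The mass of $f-g$ is at most twice the left side, so it tends to $0$ with $s$, uniformly in time. Thus $(a-c)/w\to0$ in measure for the finite measure $w\,d\lambda$.

On $\{q\le Kw\}$, \eqref{young} gives
\[
q_0\le\min\big(Kw,K(a-c)\big)+\frac{2\,\en(q_0,a-c)}{\log K}.
\]
Combine this with \eqref{high}, and let $s\to0$ and then $K\to\infty$. We obtain $\int q_0\,d\lambda\to0$. Finally $\Psi^-\le w\int_0^{q_0/w}\log^-u\,du$, whose integral tends to $0$ by dominated convergence.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{compact}
Let $s_n\to0$, and let $(f^n,q^n)$ come from $s_n$-paths of bounded cost, with dynamical costs $J^n$. Along a subsequence, $\sup_t\|f^n_t-f_t\|_{BL}\to0$, where $f$ is a renormalized solution of \eqref{controlled} for some $q$. Moreover,
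\begin{gather*}
\int\en(q,ff_*)\,d\lambda\le\liminf J^n,\\
H(f_t|M)+\int_{[0,t]}\en(q,f'f'_*)\,d\lambda\le\liminf\big(H(f^n_0|M)+J^n\big).
\end{gather*}
\end{lemma}

\begin{proof}
By Lemma \ref{Hthm}, the functions $(1+|v|)f^n_t$ form a weakly relatively compact set of $L^1$. Write $L(a^n)=G(b^n)=f^n\nu^n$, where $\nu^n$ is the collision frequency. By \eqref{young},
\begin{equation}\label{dom}
L(q^n),\ G(q^n_1)\ \le\ Kf^n\nu^n+\frac{d^n}{\log K},
\end{equation}
with $d^n$ bounded in $L^1$ and independent of $K$. For $\theta>0$ let $\beta_\theta(u)=\theta^{-1}\log(1+\theta u)$. By \eqref{dom}, the functions
\[
D\beta_\theta(f^n)=\frac{G(q_1^n)-L(q^n)}{1+\theta f^n}
\]
are weakly relatively compact in $L^1_{\rm loc}$. Also $\beta_\theta(f^n_t)-f^n_t\to0$ in $L^1$ as $\theta\to0$, uniformly in $n$ and $t$. Ascoli's theorem gives a limit $f$ in $C([0,T];\text{weak }L^1)$. Its mass is one, since $\int q_0^n\,d\lambda\to0$.

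The averaging lemma \cite{GLPS} states that if $u^n$ and $Du^n$ are weakly relatively compact in $L^1_{\rm loc}$, then their velocity averages against bounded compactly supported functions are relatively compact in $L^1_{\rm loc}$. Hence the velocity averages of $f^n$ converge strongly. In particular $\nu^n\to\nu$ and $\rho^n:=1+\int(1+|v|)f^n\,dv\to\rho$, locally in $L^1$ and almost everywhere.

The functions $a^n/\rho^n$ are tight and uniformly integrable in $L^1(\lambda)$. Testing against tensor products identifies their weak limit as $a/\rho$. Similarly $b^n/\rho^n\rightharpoonup b/\rho$. By \eqref{young}, $q^n/\rho^n$ is weakly relatively compact, and we define $q$ by writing its limit as $q/\rho$. The functions $q^n_1/\rho^n$ have the same limit.

The function $\en$ is convex and homogeneous, and $\rho^n\to\rho$ almost everywhere. The two inequalities of the lemma follow by lower semicontinuity from \eqref{convex} and \eqref{Hid}.

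It remains to identify the equation. Let $\bar\beta_\theta$, $\bar G_\theta$ and $\bar L_\theta$ be the weak limits of $\beta_\theta(f^n)$, $G(q_1^n)/(1+\theta f^n)$ and $L(q^n)/(1+\theta f^n)$, for a sequence of values of $\theta$. Then $D\bar\beta_\theta=\bar G_\theta-\bar L_\theta$, and therefore
\begin{equation}\label{twice}
D\log(1+\bar\beta_\theta)=\frac{\bar G_\theta-\bar L_\theta}{1+\bar\beta_\theta}.
\end{equation}
As $\theta\downarrow0$, $\bar\beta_\theta$ increases to $f$. The functions $G(q_1^n)/\rho^n$ and $L(q^n)/\rho^n$ converge weakly in $L^1$ to $G(q)/\rho$ and $L(q)/\rho$. Since $\theta f^n\to0$ in measure, uniformly in $n$, it follows that $\bar G_\theta\uparrow G(q)$ and $\bar L_\theta\uparrow L(q)$ almost everywhere.

Now use \eqref{dom} with $K=e^2$, and the inequality $u/(1+\theta u)\le\beta_\theta(u)$. Both $\bar G_\theta$ and $\bar L_\theta$ are at most $K\bar\beta_\theta\nu+\bar d$, where $\bar d$ is the absolutely continuous part of a weak limit of $d^n$. Dominated convergence in \eqref{twice} concludes the proof.
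\end{proof}

\begin{proof}[Proof of Theorem \ref{LLN}]
Suppose the theorem fails. Then there are $s_n\to0$ for which the event in the statement has probability bounded below along a sequence of $\eps$. By the usual law of large numbers, we may restrict this event so that the energy is bounded, $\pi^\eps_{\rm in}\to f^0$, and
\[
\frac1N\sum_i\log\frac{f^0}M(z_i)\le H(f^0|M)+o(1).
\]
The selection principle then gives sets with $\bM_\eps(E_\eps)\ge\exp(-NH(f^0|M)-o(N))$. By Proposition \ref{fixed}, their limit is an $s_n$-path starting from $f^0$ with $J=0$. This path either discards a mass at least $\eta$, or lies at distance at least $\eta$ from $\cS(f^0)$.

Lemma \ref{Hthm} excludes the first possibility for large $n$. By Lemma \ref{compact}, a subsequence converges to a renormalized solution with $q=ff_*$ which satisfies the entropy inequality. This excludes the second.
\end{proof}

\section{Large deviations}

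For a path $f$, define
\[
\cF(f)=H(f_0|f^0)+\inf_q\int\en(q,ff_*)\,d\lambda .
\]
The infimum is over the fluxes $q$ for which $f$ is a renormalized solution of \eqref{controlled}, and $\cF=+\infty$ if there is none.

To compare with \cite{BGSS1}, let $\widehat\cF$ be the functional of Rezakhanlou and Bouchet, with bounded test functions:
\[
\widehat\cF(f)=H(f_0|f^0)+\sup_p\Big\{\langle Df,p\rangle-\int ff_*\big(e^{p'+p'_*-p-p_*}-1\big)d\lambda\Big\}.
\]
Suppose that $\int ff_*\,d\lambda<\infty$. By \eqref{young}, every flux of finite cost is then integrable, so \eqref{controlled} holds in the sense of distributions. The first inequality in \eqref{young} gives $\cF(f)\ge\widehat\cF(f)$. On such paths, the theorem below therefore implies the predicted bound.

\begin{theorem}[Large deviations]\label{LD}
Let $f^0$ be a continuous probability density with $f^0\le C_0M$, and let $T>0$. For every closed set $\mathbf F$ in the Skorokhod space of paths of sub-probability measures on $\D$,
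\[
\limsup_{s\to0}\limsup_{\eps\to0}\frac1N\log\bP_\eps(\pi^\eps\in\mathbf F)\le-\inf_{f\in\mathbf F}\cF(f).
\]
Moreover, for every $\eta>0$,
\[
\lim_{s\to0}\limsup_{\eps\to0}\frac1N\log\bP_\eps(R^\eps\ge\eta)=-\infty .
\]
\end{theorem}

\begin{proof}
Fix $s$, and suppose that an event has probability at least $e^{-IN}$ along a sequence of $\eps$. By the Gaussian bound on $f^0$, we may restrict it to bounded energy. The selection principle gives subsets $E_\eps$ on which the observables converge, with
\[
e^{-IN-o(N)}\le\bP_\eps(E_\eps)\le\bM_\eps(E_\eps)\exp\Big(N\sup_{E_\eps}\langle\pi^\eps_{\rm in},\log(f^0/M)\rangle\Big).
\]
The function $\log(f^0/M)$ is upper semicontinuous and bounded above. Proposition \ref{fixed} therefore yields an $s$-path with
\[
H(f_0|f^0)+J\le I .
\]
Its cost is at most $I+\log C_0$.

If the event is $\{R^\eps\ge\eta\}$, Lemma \ref{Hthm} shows that no such path exists for small $s$. As $I$ is arbitrary, this proves the second statement.

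If the event is $\{\pi^\eps\in\mathbf F\}$, the path belongs to $\mathbf F$. Suppose that this occurs for a sequence $s_n\to0$. Lemma \ref{compact} and the lower semicontinuity of $H(\cdot|f^0)$ give a limit $f\in\mathbf F$ with $\cF(f)\le I$. This proves the first statement.
\end{proof}

\end{document}
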